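\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainlem}[thm]{Main Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HFl}{\mathit{HF}_{\mathrm{loc}}}
\newcommand{\PV}{\mathit{PV}}
\newcommand{\muhom}{\mu\mathit{hom}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Floer cohomology of holomorphic Lagrangian branes}
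\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Floer cohomology of two holomorphic Lagrangian branes is the hypercohomology of the perverse sheaf of vanishing cycles on their intersection, as proposed by Brav, Bussi, Dupont, Joyce and Szendr\H{o}i. (Outside characteristic $2$, the statement is for a suitable orientation of the intersection.) The intersection may be arbitrarily singular and non-reduced. The ambient manifold may be any compact holomorphic symplectic manifold, K\"ahler or not, or a Poisson manifold whose generalized complex structure changes type along a smooth divisor. We also show that the sheaves of vanishing cycles coming from different local holomorphic gauges glue together.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Kapustin \cite{Kap} argued on physical grounds that the A-model of a holomorphic symplectic manifold can be computed holomorphically, by deformation quantization. Brav, Bussi, Dupont, Joyce and Szendr\H{o}i \cite{BBDJS} later attached a perverse sheaf $\cP$ to the intersection of two holomorphic Lagrangians. They proposed that its hypercohomology should play the role of Floer cohomology \cite[Remark 6.15]{BBDJS}.

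Bailey showed that, under parity conditions, generalized complex manifolds \cite{Bai13} and their branes \cite{Bai17} are locally holomorphic. The paper \cite{Bai17} ends by pointing to the two proposals above, and by suggesting that a holomorphic description may give access to the difficult part of the A-model, the pseudoholomorphic curves. In this paper we carry that out for the morphism spaces between Lagrangian branes. For holomorphic Lagrangians $L_0,L_1$ of complex dimension $m$ we prove
\[
\HF^{j}(L_0,L_1)\;\cong\; H^{j-m}(L_0\cap L_1,\cP)\otimes\Lambda ,
\]
where the left side is the Floer cohomology of the real symplectic form and $\Lambda$ is the Novikov field.

The precise statement is Theorem \ref{main}. Theorem \ref{local} is a version for branes which are holomorphic only locally, in gauges that vary from point to point.

Near each of its points, $L_0\cap L_1$ is the critical locus of a holomorphic function $f$. If one function served along the whole intersection, the theorem would come down to Floer's comparison with the Morse theory of $\Re f$. In general there is no such function, and $\cP$ is glued from the local ones. We have to show that Floer theory, which is not defined by gluing, produces the same gluing.

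\subsection{Earlier work}

Solomon and Verbitsky \cite{SV} proved that, in a hyperk\"ahler manifold and for a generic phase, holomorphic Lagrangians bound no nonconstant pseudoholomorphic curves. This reduces their Floer cohomology to a local invariant of the intersection, and Section \ref{locality} is an adaptation of their argument. The local invariant was computed by Po\'zniak \cite{Poz} for clean intersections; see also \cite{Mla}. To our knowledge it has not been computed for general intersections.

On the side of sheaves, Jin \cite{Jin} related holomorphic branes in cotangent bundles to perverse sheaves, and C\^ot\'e, Kuo, Nadler and Shende \cite{CKNS} developed perverse microsheaves. Gunningham and Safronov \cite{GS} identified $\cP$ with the morphisms between deformation quantization modules. Section \ref{charts} is close in spirit to \cite{CKNS,GS}, and gives a direct proof of the comparison we need. The wider conjectural picture is described in \cite{KoSo}.

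Our bridge between Floer theory and sheaves is the theorem of Ganatra, Pardon and Shende \cite{GPS}, which extends that of Nadler and Zaslow \cite{NZ}. To apply it to the germ of a Lagrangian we use doubling, an idea taken from \cite{Gui,GPS}.

\section{Branes, vanishing cycles and Floer cohomology}

A holomorphic Poisson manifold $(M,I,\pi)$ is generalized complex \cite{Gua}. Where $\pi$ is invertible the structure is of symplectic type. After multiplying $\pi$ by a constant, its symplectic form is $\omega=\Re\Omega$, where $\Omega=\pi^{-1}$. Conversely, a \emph{holomorphic gauge} on an open subset of a real symplectic manifold is a complex structure together with a holomorphic symplectic form whose real part is $\omega$.

\begin{defn}
Let $(X,I,\Omega)$ be holomorphic symplectic of complex dimension $2m$. Let $L_0,L_1$ be properly embedded holomorphic Lagrangians with compact intersection $C$. The pair is \emph{bounded} if $X$ has a complete Hermitian metric of positive injectivity radius such that
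\begin{itemize}
\item the curvature, $I$, $\Omega$, $\Omega^{-1}$ and the second fundamental forms of the $L_i$ are bounded with all their derivatives;
\item the $L_i$ have tubular neighbourhoods of uniform size, and lie a positive distance apart outside a compact set.
\end{itemize}
\end{defn}

If $X$ is compact, every pair is bounded.

\begin{example}[Type change]\label{log}
Let $M$ be compact, and let $\pi^m$ vanish transversally along a divisor $D$, so that the generalized complex structure is stable in the sense of \cite{CG}. Let $S_0,S_1\subset M$ be compact complex submanifolds which are transverse to $D$, Lagrangian away from $D$, and have no common point on $D$. Then $L_i=S_i\setminus D$ is a bounded pair in $X=M\setminus D$. Indeed, $\Omega$ is a nondegenerate logarithmic form. In the metric given by any Hermitian structure on $TM(-\log D)$, the ends of $X$ and of the $L_i$ are asymptotically cylindrical, and the ends of $L_0$ and $L_1$ stay apart.
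\end{example}

\subsection{Vanishing cycles}

A \emph{chart} at $c\in C$ is a germ of holomorphic symplectomorphism $\kappa:(X,c)\to(T^*L_0,c)$ which is the identity on $L_0$ and takes $L_1$ to the graph of some $df$, with $f(c)=0$. Any Lagrangian fibration transverse to both $L_0$ and $L_1$ gives a chart. Near $c$, the analytic space $C$ is the critical locus of $f$. It carries the perverse sheaf of vanishing cycles
\begin{equation}\label{PV}
\PV_f=\big(R\Gamma_{\{\Re f\le 0\}}\Z_{L_0}\big)\big|_C\,[m]
\end{equation}
(see \cite[Exercise VIII.13]{KS}). The support of $\PV_f\otimes\mathbb Q$ is the whole critical locus.

The charts make $C$ a d-critical locus \cite{Bus}. An \emph{orientation} of $C$ is a square root of $K_{L_0}\otimes K_{L_1}$ over the reduced space of $C$. Spin structures on the $L_i$ provide one. We need the following part of \cite[Theorem 6.9]{BBDJS}, in its analytic form; see also \cite{Bus}.

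\begin{thm}\label{BBDJS}
An orientation determines a Verdier self-dual perverse sheaf $\cP$ of $\Z$-modules on $C$, with the following properties.
\begin{enumerate}
\item Each chart gives an isomorphism $\cP\cong\PV_f$ near $c$, canonical up to sign.
\item Suppose two charts have functions $f,f'$, and that $f'\circ\Phi=f$ for a biholomorphic germ $\Phi$ of $L_0$ which is the identity on the analytic space $C$. Then the two isomorphisms differ by $\pm\Phi^*$.
\item Twisting the orientation by a double cover of $C$ tensors $\cP$ with the associated local system.
\end{enumerate}
\end{thm}

For a field $\kk$ we write $\cP_\kk=\cP\otimes^L\kk$.

\subsection{Local Floer cohomology}\label{locfloer}

Now let $L_0,L_1$ be graded spin Lagrangians in a real symplectic manifold. Let $C$ be a compact subset of $L_0\cap L_1$ which is open in it. Identify a neighbourhood of $C$ with an open subset of $T^*L_0$, with Liouville form $\lambda=p\,dq$. We call $C$ \emph{level} if, near $C$,
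\begin{equation}\label{level}
\lambda|_{L_1}=dg\qquad\text{with}\qquad g|_C=0 .
\end{equation}
This holds if $C$ is locally connected by piecewise smooth arcs, for instance if it is locally analytic. For $\lambda$ vanishes along such arcs, so the local primitives can be normalized to vanish on $C$, and then they patch.

Suppose $C$ is level. Perturb by a small Hamiltonian, and count only the Floer strips lying in a small compact neighbourhood $V$ of $C$. By Stokes' theorem their energy tends to zero with the perturbation. By Gromov compactness they therefore stay near $C$, and away from $\del V$. The resulting cohomology, over $\Z$, is the \emph{local Floer cohomology} $\HFl(L_0,L_1;C)$; see \cite{Flo,Poz}, and \cite{Sei} for gradings and signs. It does not depend on the tame almost complex structure. The same energy estimate gives the following standard properties.
\begin{enumerate}
\item[(F1)] It is unchanged if $\omega,L_0,L_1$ vary smoothly in such a way that $C$ stays level and remains the whole intersection in a fixed neighbourhood.
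\item[(F2)] Taking the product with two curves that cross transversally in a surface only shifts the degree.
\item[(F3)] Let $K_0,K_1$ be exact Lagrangians in a cotangent bundle, cylindrical and disjoint at infinity. If $K_0\cap K_1$ is connected and level, then their Floer cohomology is the local one.
\item[(F4)] Exchanging $L_0$ and $L_1$ has the same effect as replacing $\omega$ by $-\omega$. Over a field, $\HFl^j(L_1,L_0)$ is dual to $\HFl^{n-j}(L_0,L_1)$, where $n=\dim_\R L_i$.
\end{enumerate}

\section{Statement of the theorem}

Let $\kk$ be a field. Let $\Lambda$ be the Novikov field of series $\sum a_iT^{e_i}$ with $a_i\in\kk$ and real exponents $e_i\to\infty$, and let $\Lambda_0$ be its valuation ring.

\begin{thm}\label{main}
Let $L_0,L_1$ be a bounded pair of spin holomorphic Lagrangians of complex dimension $m$ in $(X,\Omega)$, and let $C=L_0\cap L_1$. Their Floer cohomology for $\omega=\Re\Omega$ is defined, and is invariant under compactly supported real Hamiltonian isotopies. There is an orientation of $C$ such that, for every field $\kk$ and every $j$,
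\[
\HF^j(L_0,L_1;\Lambda)\;\cong\;H^{j-m}(C,\cP_\kk)\otimes_\kk\Lambda .
\]
\end{thm}

If $\kk$ has characteristic $2$, or if $H^1(C;\Z/2)=0$, then $\cP_\kk$ does not depend on the orientation. In the remaining cases we expect the orientation in the theorem to be the one given by the spin structures, but we do not prove this.

\begin{cor}\label{cor}
In the situation of Theorem \ref{main}:
\begin{enumerate}
\item If $\varphi$ is a compactly supported real Hamiltonian diffeomorphism and $\varphi(L_0)$ is transverse to $L_1$, they meet in at least $\sum_j\dim H^j(C,\cP_\kk)$ points.
\item $\HF^j(L_0,L_1;\Lambda)=0$ whenever $|j-m|>\dim_\C C$.
\end{enumerate}
\end{cor}

\begin{proof}
The first claim follows from Hamiltonian invariance. The second holds because a perverse sheaf on a compact analytic space of dimension $d$ has hypercohomology only in degrees $-d,\dots,d$.
\end{proof}

A generalized complex manifold need not have a global holomorphic gauge, and its local gauges are far from unique \cite{Bai17}. The next statement applies to the symplectic locus of any such manifold.

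\begin{thm}\label{local}
Let $L_0,L_1$ be graded spin Lagrangians in a real symplectic manifold, and let $C$ be a compact component of $L_0\cap L_1$. Suppose that each point of $C$ has a holomorphic gauge in which both Lagrangians are complex. Then there is a complex of sheaves $\cG$ on $C$ such that
\[
\HFl^*(L_1,L_0;C)\cong H^*(C,\cG),
\]
and $\cG$ is locally isomorphic to a shift of $\PV_f$ for every chart in every such gauge.
\end{thm}

The proof has three steps.
\begin{enumerate}
\item For a bounded holomorphic pair, Floer cohomology equals local Floer cohomology (Section \ref{locality}).
\item For any level intersection, local Floer cohomology is the cohomology of a sheaf $\cG$ of microlocal morphisms (Section \ref{doubling}). This step uses no complex structure.
\item In a holomorphic chart $\cG$ is the sheaf of vanishing cycles, and its transition maps agree up to sign with those of $\cP$ (Section \ref{charts}).
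\end{enumerate}

\section{Locality}\label{locality}

Fix a bounded pair, with Hermitian metric $h$, and write $\omega=h(A\cdot,\cdot)$. Since $\Omega$ has type $(2,0)$, the endomorphism $A$ anticommutes with $I$. So does the almost complex structure $J_0=A(-A^2)^{-1/2}$. The metric $|v|^2=\omega(v,J_0v)$ is $I$-invariant, and the almost complex structures
\[
J_\theta=\cos\theta\,J_0+\sin\theta\,IJ_0
\]
satisfy
\begin{equation}\label{phase}
\Omega(v,J_\theta v)=e^{i\theta}|v|^2 .
\end{equation}
In particular $\omega$ tames $J_\theta$ uniformly, for each $|\theta|<\pi/2$.

Let $\sigma$ be the Hermitian form of $(I,|\cdot|)$. Then $(\Im\Omega+i\sigma)^m$ is a complex volume form for $J_0$, so $c_1=0$. Its phase on a holomorphic Lagrangian is a universal constant. We grade $L_0$ and $L_1$ by the same lift of this constant. A transverse intersection point then has degree $m$, and the same recipe applies to every $\Re(e^{-i\theta}\Omega)$.

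\begin{lem}[after \cite{SV}]\label{nocurves}
For all but countably many $\theta\in(-\pi/2,\pi/2)$, the following $J_\theta$-holomorphic curves are constant: spheres, discs with boundary on $L_0$ or $L_1$, and strips of finite energy between $L_0$ and $L_1$.
\end{lem}

\begin{proof}
By \eqref{phase}, a nonconstant curve $u$ has $\int u^*\Omega\in e^{i\theta}\R_{>0}$. It is enough to show that these integrals lie in a countable set independent of $\theta$. For spheres and discs this is clear, because $\Omega$ vanishes on the $L_i$.

On a small neighbourhood $V$ of $C$, choose a primitive $\eta$ of $\Omega$ vanishing on $L_0$. As in \eqref{level}, we may assume $\eta|_{L_1\cap V}=d\gamma$ with $\gamma|_C=0$. For a path $x$ in $V$ from $L_0$ to $L_1$, put $\mathcal A(x)=\int_x\eta-\gamma(x(1))$. Consider rectangles $u:[s_-,s_+]\times[0,1]\to X$ with sides on $L_0,L_1$ and ends $x_\pm$ in $V$. By Stokes' theorem,
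\[
\int u^*\Omega-\mathcal A(x_+)+\mathcal A(x_-)
\]
is invariant under homotopies of such rectangles, so it takes countably many values. Now truncate a strip of finite energy. As $s_\pm\to\pm\infty$, the ends $x_\pm$ approach $C$ and their lengths tend to zero. Hence $\mathcal A(x_\pm)\to0$, and the integral over the strip is one of these values.
\end{proof}

Fix such a $J=J_\theta$. Choose a compactly supported Hamiltonian $H$ whose chords from $L_0$ to $L_1$ are nondegenerate. Choose a generic path $J_t$ of tame structures, equal to $J$ at $t=0,1$ and outside a compact set. The Floer complex is the free $\Lambda_0$-module on the chords, and its differential $d$ counts rigid strips $u$ with weight $\pm T^{E(u)}$, where $E$ is the energy.

Boundedness and the monotonicity lemma \cite{Sik} confine strips of bounded energy to a compact set. Discs cannot bubble off, by Lemma \ref{nocurves}. Spheres are avoided generically, because $c_1=0$ \cite{HS}. So the usual construction applies: $d^2=0$, and the cohomology $\HF(L_0,L_1;\Lambda)$ of the complex tensored with $\Lambda$ is independent of $H$ and $J_t$.

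\begin{prop}\label{globloc}
$\HF^j(L_0,L_1;\Lambda)\cong\HFl^j(L_0,L_1;C;\kk)\otimes_\kk\Lambda$.
\end{prop}

\begin{proof}
We first bound the torsion of the cohomology over $\Lambda_0$. For Hamiltonians with $|H|\le1$, the continuation maps and the homotopies between their composites and the identity become defined over $\Lambda_0$ after multiplication by a fixed power of $T$. For one such $H$ the torsion is finitely generated, so some power of $T$ kills it. Hence there is a $\beta$ such that $T^\beta$ kills the torsion for all such $H$ and all $J_t$. Fix $E>\max(\beta,1)$.

We claim that if $H$ is small and $J_t$ is close to $J$, then every strip of energy at most $E$ lies in the neighbourhood $V$ used to define $\HFl$. If not, take a sequence of such strips, with data tending to $(0,J)$, and translate each so that it has a point outside $V$ on $\{0\}\times[0,1]$. There is no bubbling, by Lemma \ref{nocurves}. So a subsequence converges locally to a $J$-holomorphic strip of finite energy which is not contained in $C$. That strip is nonconstant, contradicting the same lemma.

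For such data we therefore have $d\equiv d_0 \bmod T^E$, where $d_0$ counts only strips in $V$. The energy of a strip in $V$ is the difference of the actions of its ends. These actions may be assumed smaller than $1/2$ in absolute value. Rescaling each generator by $T$ to the power of its action turns $d_0$ into the local differential over $\kk$. Thus $d_0$ has the same rank as the local differential, and its nonzero elementary divisors over $\Lambda_0$ are $T^e$ with $e\le1$.

The nonzero elementary divisors of $d$ have $e\le\beta$. Matrices congruent modulo $T^E$ have the same elementary divisors with $e<E$. So $d$ and $d_0$ have the same rank in each degree.
\end{proof}

\section{The doubling}\label{doubling}

We use the microlocal theory of sheaves as in \cite{KS}, with coefficients in $\Z$. A sheaf is \emph{simple} along a Legendrian if its microstalk there is a shift of $\Z$.

\subsection{From Lagrangians to sheaves}

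The following is \cite[Theorem 1.1]{GPS}. Here $\mathcal W$ is the partially wrapped Fukaya category, and $\mathrm{Sh}_\Sigma(N)^c$ denotes the compact objects among sheaves whose microsupport at infinity lies in $\Sigma$.

\begin{thm}\label{GPS}
Let $N$ be a real analytic manifold and $\Sigma\subset S^*N$ a closed subanalytic isotropic subset. There is an equivalence
\[
\operatorname{Perf}\mathcal W(T^*N,\Sigma)^{\mathrm{op}}\simeq\mathrm{Sh}_\Sigma(N)^c .
\]
It takes the linking disc at a smooth Legendrian point of $\Sigma$ to a corepresentative of the microstalk there. It takes the cotangent fibre at a point outside the projection of $\Sigma$ to a corepresentative of the stalk.
\end{thm}

\begin{lem}\label{sheaves}
Let $N$ be closed and spin. Let $K_0,K_1\subset T^*N$ be exact, cylindrical, graded spin Lagrangians whose boundaries at infinity are disjoint. Then there are $F_0,F_1\in D^b(\Z_N)$ such that
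\begin{enumerate}
\item the microsupport of $F_i$ at infinity is $\del K_i$, and $F_i$ is simple along it;
\item outside a small neighbourhood of the projection of $\del K_0\cup\del K_1$, the stalk of $F_i$ at $x$ has cohomology $\HF(K_i,T^*_xN)$, up to shift;
\item $\operatorname{Ext}^*(F_0,F_1)\cong\HF^*(K_1,K_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\Sigma=\del K_0\sqcup\del K_1$. A small contact isotopy makes this Legendrian real analytic. We may apply that isotopy to the Lagrangians, and undo it on the sheaves by \cite{GKS}. So we assume that $\Sigma$ is analytic.

For small $s>0$, let $K_i^{s}$ be the push-off of $K_i$ by time $-s$ of a Reeb flow. It is an object of $\mathcal W(T^*N,\Sigma)$, and we let $F_i$ be the corresponding sheaf. As $s$ decreases to $0$, the $K_i^s$ form a positive isotopy whose boundary converges to the stop. It is therefore a cofinal wrapping \cite[Lemma 2.2]{GPSd}. So for any object $L$, the morphisms from this object to $L$ are $\HF(K_i^{s},L)$ for all sufficiently small $s$.

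Taking for $L$ the push-off of the other Lagrangian gives (3). Taking a cotangent fibre gives (2). Now take for $L$ the linking disc at $y\in\Sigma$, which lies in a small conic neighbourhood of $y$. For small $s$ it meets $K_i^s$ transversally in one point if $y\in\del K_i$, and misses it otherwise. This gives (1). Finally, the $F_i$ are bounded because they are constructible with perfect generic stalks and perfect microstalks.
\end{proof}

\subsection{The double of a Lagrangian germ}

Return to the setting of Section \ref{locfloer}, with $C$ connected and level. By doubling a compact neighbourhood of $C$ in $L_0$ along its boundary, we place it in a closed spin manifold $Q$. Let $W$ be a small open neighbourhood of $C$ in $L_1$. It is embedded in $T^*Q$ by $x\mapsto(q(x),p(x))$. We may assume that it meets the zero section only in $C$, and that $|g|<1/2$ on it.

Let $(t,\tau)$ be coordinates on $T^*\R$. We regard $J^1Q$, with contact form $dt+p\,dq$, as the hypersurface $\{\tau=1\}$ in $T^*(Q\times\R)$. It contains the Legendrians
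\[
Y_0=\{p=0,\ t=0\},\qquad Y_1=\{(q(x),p(x),t=-g(x)) : x\in W\},
\]
and $Y_0\cap Y_1=C$.

The germ $Y_1$ is not closed, so Lemma \ref{sheaves} does not apply to it. We replace it by two parallel copies joined along a cusp edge, and fill these by a Lagrangian, as in the birth cobordism of \cite{EHK}.

Choose a smooth $b:W\to(-\infty,1]$, equal to $1$ near $C$, with $0$ a regular value and $\{b\ge0\}$ compact. Choose a smooth $a:(0,\infty)\to[0,\infty)$ with $a(1)>1$, with $a'<0$ on $(0,2)$, and with $a=0$ on $[2,\infty)$. Then
\[
B=\{(x,\tau,y)\in W\times(0,\infty)\times\R \;:\; y^2=b(x)-a(\tau)\}
\]
is a smooth hypersurface, contained in $\{\tau>1\}$. Use coordinates $(x,\xi,u,\tau)$ on $T^*(W\times\R)$, with Liouville form $\xi\,dx+\tau\,du$. For small $\eps>0$, map $B$ to $T^*(W\times\R)$ by
\begin{equation}\label{double}
\xi=\tfrac32\,\eps\,\tau y\,db,\qquad u=-\eps y\big(y^2-\tfrac32\tau a'(\tau)\big).
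\end{equation}

This is an exact, cylindrical Lagrangian embedding, for the following reasons.
\begin{itemize}
\item With $z=\eps\tau y^3$ we have $\xi=d_xz$ and $u=-\del_\tau z$. So the Liouville form pulls back to $d(\tau u+z)$.
\item The map is injective, since $(x,\tau)$ determines $|y|$, and $u$ has the sign of $-y$.
\item It is clearly an immersion where $y\ne0$. Where $y=0$, one of $db$ and $a'$ is nonzero, so $\del_y(\xi,u)\neq0$.
\item For $\tau\ge2$ the image is conic.
\end{itemize}

The Legendrian neighbourhood theorem identifies a neighbourhood of the zero section of $J^1W$ with a neighbourhood of $Y_1$, preserving the contact forms. For small $\eps$, its homogeneous extension carries \eqref{double} to a Lagrangian
\[
K_1\subset T^*(Q\times\R),\qquad\text{lying in }\{|t|<1,\ \tau>1\}.
\]
Since $B$ is homotopy equivalent to $\{b>0\}\subset W$, the grading and spin structure of $L_1$ induce such structures on $K_1$.

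Over the region where $b=1$ we have $\xi=0$, and $\tau$ and $u$ depend only on the position along the curve $\{y^2=1-a(\tau)\}$. There $K_1$ consists of the points
\begin{equation}\label{nearC}
\big(q(x),\ \tau\,p(x),\ t=u-g(x),\ \tau\big).
\end{equation}
For small $\eps$, the cotangent coordinate along $Q$ is nonzero on the rest of $K_1$. At infinity, \eqref{nearC} gives the two translates of $Y_1$ by $\pm\eps$ in the $t$ direction.

Let $\Gamma\subset T^*\R$ be a U-shaped curve. It comes down the ray $\{t=-1\}$ to $\tau=1$, crosses over below $\tau=1$ as a graph over $(-1,0)$, and goes up the ray $\{t=0\}$. Put $K_0=Q\times\Gamma$. We regard both Lagrangians as lying in $T^*N$, where $N=Q\times\R/4\Z$. Their boundaries are disjoint.

\begin{lem}\label{floerside}
$\HF(K_1,K_0)\cong\HFl(L_1,L_0;C)$, up to shift.
\end{lem}

\begin{proof}
A point of $K_0\cap K_1$ has the form \eqref{nearC} with $p(x)=0$ and $t=0$. So $x\in C$, $g(x)=0$, and hence $u=0$ and $y=0$. The intersection is thus one copy of $C$, at the level $\tau_1$ where $a(\tau_1)=1$. By (F3), the Floer cohomology is local.

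Near this intersection we use $y$ as a parameter, and note that $u'(0)\neq0$. For $0\le r\le1$, deform $K_1$ to
\[
\big(q(x),\ (\tau_1+r(\tau-\tau_1))\,p(x),\ t=u-r\,g(x),\ \tau\big).
\]
The Liouville form pulls back to $(1-r)\tau_1\,dg+\tau\,du$, which is closed. So these submanifolds are Lagrangian, and they all meet $K_0$ in the same level set $C$. At $r=1$ we have $K_1$. At $r=0$ we have the product of a rescaled copy of $W$ with a curve transverse to $\Gamma$. Apply (F1) and (F2), and then (F1) again to undo the rescaling.
\end{proof}

\subsection{The Main Lemma}

\begin{mainlem}\label{mainlemma}
Let $C$ be connected and level. There is an $F\in D^b(\Z_{Q\times\R})$ whose microsupport near $C\subset J^1Q$ is the cone over $Y_1$, and which is simple along it, such that
\[
\HFl^*(L_1,L_0;C)\cong H^*(C,\cG),\qquad\text{where}\quad \cG=\big(R\Gamma_{\{t\ge0\}}F\big)\big|_{C\times\{0\}} .
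\]
\end{mainlem}

\begin{proof}
Apply Lemma \ref{sheaves} to $K_0$ and $K_1$. A cotangent fibre meets $K_0$ once if $-1<t<0$, and not at all if $t\notin[-1,0]$. The microsupport of $F_0$ at infinity consists of the positive conormals of the two walls $t=-1$ and $t=0$. Therefore, up to shift,
\[
F_0\cong\cL\boxtimes\Z_{[-1,0)}
\]
for a rank one local system $\cL$ on $Q$. Likewise $F_1$ vanishes outside $\{|t|<1\}$. So we may regard both as sheaves on $Q\times\R$.

Let $G$ be the direct image of $F_1\otimes\cL^\vee$ under the proper map $t:Q\times\R\to\R$. The only points of $\del K_1$ with $p=0$ lie over $C\times\{\pm\eps\}$. By the microsupport estimate for proper direct images \cite[Proposition 5.4.4]{KS}, $G$ is locally constant away from $\pm\eps$. In particular it vanishes for $t<-\eps$. Up to shift, it follows that
\[
R\!\operatorname{Hom}(F_0,F_1)\cong R\Gamma((-\infty,0),G)\cong G_{-\eps}\cong\big(R\Gamma_{\{t\ge-\eps\}}G\big)_{-\eps}.
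\]
By proper base change, the last term is
\[
R\Gamma\Big(Q\times\{-\eps\},\ R\Gamma_{\{t\ge-\eps\}}(F_1\otimes\cL^\vee)\Big).
\]
The sheaf here is supported at points where $dt$ lies in the microsupport of $F_1$, hence on $C\times\{-\eps\}$.

Let $F$ be $F_1\otimes\cL^\vee$, translated by $\eps$ in $t$ and suitably shifted. The result follows from Lemma \ref{floerside} and part (3) of Lemma \ref{sheaves}.
\end{proof}

\section{Changing the chart}\label{charts}

\subsection{Microlocal morphisms}

We recall some facts from \cite[Sections 4.4, 6.1, 6.6, 7.2 and 7.5]{KS}. Let $Y$ be a germ of Legendrian at a point $c$ of a cosphere bundle. In the derived category localized at $c$, a simple sheaf along $Y$ exists and is unique up to shift, and its only automorphisms are $\pm1$.

For two such germs, let $\mu(Y,Y')$ be $\muhom$ between the corresponding simple sheaves. It is the germ of a complex on $Y\cap Y'$. Once its shift is fixed, it is well defined up to an isomorphism which is canonical up to sign.

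A germ $\chi$ of contactomorphism is quantized by a kernel which is simple along its graph. This induces an isomorphism
\[
\chi_*:\mu(Y,Y')\cong\chi^{-1}\mu(\chi Y,\chi Y'),
\]
which is canonical, and compatible with composition, up to sign.

Along $Y_0$ we have $\muhom(\Z_{\{t\ge0\}},F)=(R\Gamma_{\{t\ge0\}}F)|_{t=0}$. So the sheaf $\cG$ of the Main Lemma is locally $\mu(Y_0,Y_1)$.

For a real function $v$ on $Q$, let $Y(v)=\{p=dv,\ t=-v\}$. The sheaf $\Z_{\{t+v\ge0\}}$ is simple along it. The part of its support in $\{t<0\}$ projects onto $\{v>0\}$, with intervals as fibres. The local cohomology triangle therefore gives
\begin{equation}\label{graph}
\mu(Y_0,Y(v))\cong\big(R\Gamma_{\{v\le0\}}\Z_Q\big)\big|_{\{v=0,\ dv=0\}},
\end{equation}
naturally with respect to diffeomorphisms of $Q$.

\begin{lem}\label{isotopy}
Let $\chi_s$, $s\in[0,1]$, be a smooth family of germs of contactomorphisms. Suppose that the germs $\chi_sY$ and $\chi_sY'$, and the restriction of $\chi_s$ to $Y\cap Y'$, are independent of $s$. Then $(\chi_0)_*=\pm(\chi_1)_*$.
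\end{lem}

\begin{proof}
Let $H_s$ be the homogeneous Hamiltonian of the isotopy. It vanishes on $\chi_sY$ and $\chi_sY'$, because the flow preserves these Legendrians. Adjoin $s$ to the base, with dual coordinate $\rho$, and consider the homogeneous symplectomorphism
\[
(\zeta,s,\rho)\longmapsto\big(\chi_s\zeta,\ s,\ \rho-H_s(\chi_s\zeta)\big).
\]
It takes $Y\times\{\rho=0\}$ to $\chi_0Y\times\{\rho=0\}$, and similarly for $Y'$.

Quantize it near a given $s_0$. Simple sheaves along these Legendrians may be taken to be pulled back from a slice. So we obtain an isomorphism
\[
\mu(Y,Y')\boxtimes\Z_\Delta\;\cong\;\chi_0^{-1}\mu(\chi_0Y,\chi_0Y')\boxtimes\Z_\Delta
\]
over a small interval $\Delta\ni s_0$. The slices are non-characteristic, and the kernel restricts on each to a quantization of $\chi_s$. Hence this isomorphism restricts to $\pm(\chi_s)_*$ at each $s\in\Delta$. Pull-back along a projection with fibre $\Delta$ is fully faithful, so the restriction does not depend on $s$.
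\end{proof}

\subsection{Holomorphic charts}

Suppose that $L_0$ and $L_1$ are complex in a holomorphic gauge near $c\in C$, and let $\kappa$ be a chart with function $f$. Taking real parts identifies the holomorphic and real cotangent bundles of $L_0$. Comparing $\kappa$ with our real Weinstein neighbourhood then gives a germ of symplectomorphism of $T^*Q$. It lifts uniquely to a strict contactomorphism of $J^1Q$ fixing $c$. This lift preserves $Y_0$ and takes $Y_1$ to $Y(\Re f)$. By \eqref{PV} and \eqref{graph} we obtain an isomorphism near $c$,
\begin{equation}\label{psi}
\psi_\kappa:\cG\xrightarrow{\ \sim\ }\PV_f[e],
\end{equation}
for some integer $e$. It is canonical up to sign.

\begin{proof}[Proof of Theorem \ref{local}]
The set $C$ is locally analytic, so it is level and open in $L_0\cap L_1$. Combine Main Lemma \ref{mainlemma} with \eqref{psi}.
\end{proof}

It remains to compare two charts in the same gauge. We do this by a Moser argument, like those of \cite[Section 3]{BBDJS}.

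\begin{prop}\label{transition}
Let $\kappa,\kappa'$ be charts at $c$, with functions $f,f'$. There is a biholomorphic germ $\Phi$ of $L_0$, equal to the identity on the analytic space $C$, such that $f'\circ\Phi=f$ and $\psi_\kappa=\pm\Phi^*\circ\psi_{\kappa'}$.
\end{prop}

\begin{proof}
We first join the charts by a path. The map $\kappa'\kappa^{-1}$ fixes the zero section pointwise. In local coordinates it therefore has a generating function $\langle q,p'\rangle+S(q,p')$, where $S$ vanishes to second order in $p'$. For $w\in\C$, replacing $S$ by $wS$ gives another such symplectomorphism, which we compose with $\kappa$. The result is a chart provided that the image of $L_1$ is transverse to the fibre at $c$. This is the nonvanishing of a polynomial in $w$, and it holds at $w=0$ and $w=1$. A path in $\C$ avoiding the roots gives charts $\kappa_s$ with $\kappa_0=\kappa$ and $\kappa_1=\kappa'$. Let $f_s$ be their functions. The ideal $(df_s)$ is the ideal of $C$ in $L_0$, for every $s$.

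Each $\kappa_s$ is the identity on $L_0$. So the isotopy has a holomorphic Hamiltonian which vanishes to second order on the zero section. The Hamilton--Jacobi equation, with $f_s(c)=0$, then takes the form
\[
\del_sf_s=\sum_{i,j}h_s^{ij}\,\del_if_s\,\del_jf_s
\]
for holomorphic functions $h^{ij}_s$. Let $\Phi_s$ be the flow of the vector field $-\sum h_s^{ij}\,(\del_if_s)\,\del_j$. Its coefficients lie in the ideal of $C$. Hence $\Phi_s$ is defined near $c$ for all $s\in[0,1]$, and is the identity on the analytic space $C$. By construction $f_s\circ\Phi_s=f$.

Compose $\kappa_s$ with the cotangent lift of $\Phi_s^{-1}$. For every $s$, the composite takes $L_0$ to the zero section, takes $L_1$ to the graph of $df$, and is the identity on $C$. So Lemma \ref{isotopy} applies to the contact lifts. The induced isomorphism is $\psi_\kappa$ at $s=0$. At $s=1$ it is $\Phi_1^*\circ\psi_{\kappa'}$, by the naturality of \eqref{graph}. Take $\Phi=\Phi_1$.
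\end{proof}

\subsection{Proof of the theorem}

Floer cohomology and its invariance were established in Section \ref{locality}. By Proposition \ref{globloc}, it is the direct sum of the local Floer cohomologies of the components of $C$. We may therefore fix one component, and call it $C$.

\begin{proof}[Proof of Theorem \ref{main}, part 1: the sheaf]
\renewcommand{\qedsymbol}{}
Give $C$ any orientation. Each $\PV_f$ is perverse and has full support. So the integer $e$ in \eqref{psi} is independent of the chart and locally constant, hence constant.

Composing $\psi_\kappa$ with the isomorphism of Theorem \ref{BBDJS}(1) gives a local isomorphism $\cG[-e]\cong\cP$, defined up to sign. By Proposition \ref{transition} and Theorem \ref{BBDJS}(2), it does not depend on the chart. These local isomorphisms form a double cover of $C$. Since perverse sheaves and their morphisms glue, $\cG[-e]$ is $\cP$ tensored with the local system of that cover. By Theorem \ref{BBDJS}(3), we can change the orientation so that $\cG\cong\cP[e]$.

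The Main Lemma now gives $\HFl^j(L_1,L_0;C)\cong H^{j+e}(C,\cP)$ over $\Z$. By universal coefficients, the same holds over every field.
\end{proof}

\begin{proof}[Proof, part 2: the degree]
The forms $\Re(e^{-i\theta}\Omega)$, for $0\le\theta\le\pi$, join $\omega$ to $-\omega$. For all of them, $L_0$ and $L_1$ are graded Lagrangians and $C$ is level. By (F1) and the first half of (F4),
\[
\HFl^j(L_0,L_1;C)\cong\HFl^j(L_1,L_0;C).
\]
By the second half of (F4), the Betti numbers of these groups over any field are symmetric about degree $m$. Those of $H^*(C,\cP_\kk)$ are symmetric about degree $0$, by Verdier duality. If they are nonzero for some field, then $e=-m$. If they vanish for every field, the value of $e$ is irrelevant. In either case
\[
\HFl^j(L_0,L_1;C;\kk)\cong H^{j-m}(C,\cP_\kk).
\]
Together with Proposition \ref{globloc}, this proves the theorem.
\end{proof}

\section{Examples}

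\subsection{Holomorphic one-forms}

Let $\alpha$ be a closed holomorphic $1$-form on a compact spin complex manifold $Z$ of dimension $m$. Let $L_0$ be the zero section of $T^*Z$, and $L_1$ the graph of $\alpha$. The pair is bounded, for a Hermitian metric that is homogeneous of degree one at infinity. Its Floer cohomology is the Novikov cohomology of $\Re\alpha$ \cite{Poz}.

Theorem \ref{main} says that the mod $2$ Novikov Betti numbers are those of the vanishing cycles along the zero scheme of $\alpha$. In characteristic zero, comparisons of this kind are studied in \cite{KoSo}. For instance, let $Z$ be a curve of genus $g\ge2$ and let $\alpha$ have a single zero. Then $C$ is a point of Milnor number $2g-2$, and both sides have rank $2g-2$, in degree $1$.

\subsection{Branes through the complex locus}

Let $\pi$ be a Poisson structure on $\C P^2$ vanishing on a smooth cubic $D$. Smooth curves are branes for the associated generalized complex structure \cite{CG09}. Take two of them, of degrees $d_0$ and $d_1$, transverse to $D$ and with no common point on $D$. By Example \ref{log} and Theorem \ref{main}, their Floer cohomology is defined. It has rank $d_0d_1$ and lies in degree $1$, whatever tangencies the curves have.

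The product of $\C P^2$ with a compact holomorphic symplectic manifold also falls under Example \ref{log}. In such products the branes can meet along singular spaces of positive dimension.

\section{Connection to quantization}

Let $X$ be compact. A holomorphic Lagrangian with a spin structure has a canonical quantization, which is a module over the deformation quantization of $X$, linear over $\C((\hbar))$. Gunningham and Safronov \cite{GS} identify the sheaf of morphisms between two such modules with the image of $\cP_\C[-m]$ under a Riemann--Hilbert functor. Here $C$ is oriented by the spin structures.

Combining their theorem with ours, the $\operatorname{Ext}$ groups between the quantized branes have the same dimensions as the Floer cohomology groups. This holds as stated when $H^1(C;\Z/2)=0$, and in general after twisting the sheaf of morphisms by a local system with holonomy $\pm1$. It is Kapustin's proposal \cite{Kap} at the level of morphism spaces between Lagrangian branes, with no assumption on how the branes meet.

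We have not proved an equivalence of categories. That would require matching the Floer products with the composition of morphisms of modules. Nor have we treated branes that meet each other on the complex locus, or the coisotropic branes of Kapustin and Orlov \cite{KO}, for which there are other approaches in \cite{BG,LYY}.

\end{document}
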